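# The Bonamy–Bousquet conjecture and a polynomial gap in the Moore bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let M(d,k) be the Moore bound. Bonamy and Bousquet conjectured that, for each k, the kth power of a connected graph of maximum degree d ≥ 3 is (M(d,k) − k)-choosable, with finitely many exceptions. We prove this. For every fixed k ≥ 3 and large d we save a positive power of d. In particular, the defect in the degree–diameter problem tends to infinity for every fixed diameter k ≥ 3; this was known only for k = 3, 5. We also prove the analogous result for cages of every girth g ≥ 7 other than 8, 10 and 12.

## 1. Introduction

Graphs are finite and simple. The power G^k joins distinct vertices at distance at most k in G. We write ch for the list chromatic number and ω for the clique number. If G has maximum degree at most d, then greedy colouring gives

$$\omega(G^k)\le \operatorname{ch}(G^k)\le M(d,k):=1+d\sum_{i=0}^{k-1}(d-1)^i .$$

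**Conjecture (Bonamy and Bousquet [4]).** For each k ≥ 2, all but finitely many connected graphs G with Δ(G) ≥ 3 satisfy ch(G^k) ≤ M(Δ(G),k) − k.

As in [17], we omit k = 1, where all complete graphs are exceptions. The degree is not fixed in the conjecture, so it includes a statement about graphs of diameter k and large degree.

### Previous results

*Colouring.* Cranston and Rabern [6] proved the case k = 2. For k ≥ 3, Bonamy and Bousquet [4] proved ch(G^k) ≤ M(d,k) − 2. For ordinary colouring, Pierron [17] saved k − 2 colours, and Θ((d−1)^{k/12}) colours for large k, with finitely many exceptions *for each fixed d*. He notes that this does not imply the conjecture.

*Diameter.* The *defect* of a graph of maximum degree d and diameter k is M(d,k) minus its order. For d,k ≥ 3 it is at least 2; see [3, 7, 16]. Bermond and Bollobás asked whether the least possible defect is unbounded, and Filipovski and Jajcay [8] related this question to Ramanujan graphs. Garbe [9] recently answered it by showing that the least defect tends to infinity with d for k ∈ {3,5}. Cames van Batenburg and Korsky [5] showed that it is o(d^k) for every k.

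*Girth.* A d-regular graph of girth at least g has at least n₀(d,g) vertices, where n₀(d,2k+1) = M(d,k) and n₀(d,2k+2) = 2∑_{i=0}^k (d−1)^i. Garbe [9] gave the first unbounded improvements of this bound, for g = 7 and g = 11.

### New results

**Theorem 1.** The Bonamy–Bousquet conjecture is true.

**Theorem 2.** For every k ≥ 3 there are c > 0 and d₀ such that, for d ≥ d₀, every graph G of maximum degree at most d satisfies

$$\operatorname{ch}(G^k)\le M(d,k)-d^{c}.$$

In particular, if G has diameter at most k, then it has at most M(d,k) − d^c vertices.

**Theorem 3.** For every g ≥ 7 with g ∉ {8,10,12} there are c > 0 and d₀ such that, for d ≥ d₀, every d-regular graph of girth at least g has at least n₀(d,g) + d^c vertices.

Generalized polygons show that Theorem 3 fails for g = 6, 8, 12. Among g ≥ 5, it therefore leaves only g = 5 and g = 10 undecided. We do not compute the exponents c, and we claim no improvement on Garbe's bounds for the order in the cases he treats.

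### Method

The colouring arguments use the scheme that Hu, Kong and Xue [10] apply to strong edge-colouring; see also [11], and [4, 17] for powers. One plants repeated colours near a root and colours everything else towards the root. Each uncoloured neighbour and each repetition saves a colour.

For k ≥ 3 we arrange that this ordering never gets stuck, so only the root matters. Two problems remain.

- For small d, we plant the repetitions one at a time along a long shortest path, which serves as the root. Colours cannot be permuted in a list colouring, as they are in [10]. A polynomial identity collects the savings instead (Section 3).
- For large d, a root exists unless G^k has a clique of almost Moore size (Section 2). We exclude such cliques by studying the algebraic conjugates of the eigenvalues (Sections 4 and 5).

Throughout, k ≥ 3, d ≥ 3, h = k+1 and M = M(d,k). We write B(v) for the ball of radius k about v. Two vertices are *far* if their distance exceeds k.

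## 2. Counting savings

In a d-regular graph, exactly M − 1 non-backtracking walks of length between 1 and k start at each vertex v. Call them the *walks from v*.

**Lemma 4.** Let G be d-regular, and let G^k be partially coloured from lists L of size M − t. Let v be uncoloured and let W be a set of walks from v. If at most |W| − t colours of L(v) appear on the ends of these walks, then some colour is available at v.

*Proof.* At most (M − 1 − |W|) + (|W| − t) < M − t colours of L(v) are forbidden. ∎

We create savings as follows. Let a,b ∈ B(x) be far and uncoloured, and suppose that each has more than |L(x)|/2 available colours. Then either they have a common available colour, or one of them has an available colour outside L(x). So we can colour both using at most one colour of L(x). We call this *planting the pair a,b for x*.

**Proposition 5.** Let t ≥ 1 be an integer, and let G be connected and d-regular with d ≥ 4t². If ω(G^k) ≤ M − 4t², then ch(G^k) ≤ M − t.

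*Proof.* Fix lists of size M − t, a vertex u, and a set R of t neighbours of u.

For each x ∈ R with |B(x)| > M − t, plant t pairs for x in B(x) ∖ R, with all pairs disjoint. At most 2t² vertices are coloured in total. Thus B(x) ∖ R always has more than M − 2t − 2t² ≥ ω(G^k) uncoloured vertices, and so contains an uncoloured far pair. Each uncoloured vertex has at least M − t − 2t² > (M − t)/2 available colours, so the pair can be planted.

Next colour the remaining vertices outside R in order of non-increasing distance from u. Consider v at distance r from u.

- If r ≤ 2, then B(v) contains the t uncoloured vertices of R.
- If r ≥ 3, take the vertex two steps from v on a shortest path to u. Its d neighbours lie in B(v) and are closer to u than v is. At least d − 2t² ≥ t of them are uncoloured.

In both cases Lemma 4 applies.

Finally colour each x ∈ R. If |B(x)| ≤ M − t, then x has fewer than M − t neighbours in G^k. Otherwise apply Lemma 4 to shortest paths from x to the 2t vertices planted for x. ∎

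## 3. Graphs of large diameter

We use two standard facts.

First, let H be a graph on an ordered vertex set, and put Q = ∏_{ij∈E(H), i<j}(z_j − z_i). If ∏ z_i^{e_i} has a nonzero coefficient in Q, then H is colourable from any lists of sizes e_i + 1 (Alon and Tarsi [1]). Prowse and Woodall [18] used this method for powers of cycles.

Second, if the C_i are finite nonempty sets of reals and deg F ≤ ∑(|C_i| − 1), then the coefficient of ∏ z_i^{|C_i|−1} in F equals

$$\sum_{z\in\prod C_i}\frac{F(z)}{\prod_i\prod_{\alpha\in C_i\setminus\{z_i\}}(z_i-\alpha)}. \tag{1}$$

This is the coefficient formula of [12, 13, 20].

Put N = k(k+1)/2. Define r_N, r_{N−1}, …, r_1, in this order, to be the sequence

$$k,k-1,\dots,1;\quad k,k-1,\dots,2;\quad\dots;\quad k.$$

Start with (a₀,…,a_k) = (0,1,…,k), and subtract 1 from coordinates r_N, r_{N−1}, …, r_1 in turn. This ends at the zero vector. Moreover,

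$$a_r=a_{r-1}+1\quad\text{just before each decrease of coordinate } r. \tag{2}$$

Put ℓ = 6h(N+1) + k, and s_j = 6hj + r_j for 1 ≤ j ≤ N.

**Lemma 6.** Let H be the kth power of the path 0,1,…,ℓ. Let S = {p₁,…,p_N}, where p_j ∈ {s_j, s_j + h}. Suppose that each vertex i has a list of size at least deg_H(i) + 1 − k, and at least one more if i ∈ S. Then H is colourable from these lists.

*Proof.* We have deg_H(i) = min(i,k) + min(ℓ−i,k). Put e_i = deg_H(i) − k + 1_S(i). The coefficient of ∏ z_i^{e_i} in Q equals the coefficient of ∏ z_i^{min(i,k)+1_S(i)} in

$$F=Q\prod_{j=0}^k z_{\ell-k+j}^{\,j}.$$

We show that this coefficient is 1.

Let C = {1,…,h}. Take C_i = {1,…,i+1} for i < k, C_i = C ∪ {0} for i ∈ S, and C_i = C otherwise. Since deg F = ∑ min(i,k) + N, formula (1) applies. Only proper colourings contribute to it. Put

$$u_i=\frac{\prod_{j=1}^{\min(i,k)}(z_i-z_{i-j})}{\prod_{\alpha\in C_i\setminus\{z_i\}}(z_i-\alpha)} .$$

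For s ≥ k and a vector a of nonnegative integers indexed modulo h, define

$$T(s,a)=\sum\ \prod_{i=0}^{s}u_i\prod_{i=s-k}^{s}z_i^{a_i},$$

where the sum is over proper colourings z₀,…,z_s with z_i ∈ C_i. Since ℓ ≡ k (mod h), the required coefficient is T(ℓ,(0,1,…,k)).

Suppose that s ≥ h and none of s−h,…,s lies in S. Then z_s = z_{s−h} is forced and u_s = 1. Hence

$$T(s,a)=T(s-1,a). \tag{3}$$

Now let p ∈ S, and suppose that a_p = a_{p−1} + 1. Obtain a′ from a by subtracting 1 from coordinate p. We claim that

$$T(p+h,a)=T(p-1,a'). \tag{4}$$

Note that p is the only element of S in [p−h, p+h].

Consider the terms with z_p ≠ 0. Here z_i = z_{i−h} is forced for p ≤ i ≤ p+h. Also u_p = 1/z_p and u_{p+1} = … = u_{p+h} = 1. These terms sum to T(p−1,a′).

For the terms with z_p = 0, fix z₀,…,z_{p+k−1}. Exactly two colours α,β of C are absent from z_{p+1},…,z_{p+k−1}. The two proper extensions are (z_{p+k},z_{p+h}) = (α,β) and (β,α). In the first, u_{p+k} = α/(α−β) and u_{p+h} = 1. Up to a factor common to both extensions, it contributes

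$$\frac{\alpha}{\alpha-\beta}\,\alpha^{a_{p-1}}\beta^{a_p}=\frac{(\alpha\beta)^{a_p}}{\alpha-\beta}.$$

The second contributes the negative of this. So these terms cancel, which proves (4).

Apply (3) and (4) from right to left. Since p_j ≡ r_j (mod h), property (2) gives the hypothesis of (4) at every p_j. We arrive at T(k,0). This equals 1, because z_i = i+1 is forced and u_i = 1 for i ≤ k. ∎

**Proposition 7.** If G is connected and d-regular with diameter at least ℓ, then ch(G^k) ≤ M − k.

*Proof.* Fix lists of size M − k and a shortest path X = x₀…x_ℓ. Call x_i *good* if |B(x_i)| < M or B(x_i) ∖ X contains a far pair.

*Step 1: for each j, at least one of x_{s_j} and x_{s_j+h} is good.*

Suppose not. For this step, shift indices so that the two vertices are x₀ and x_h. Then K = B(x₀) ∖ X and K′ = B(x_h) ∖ X are cliques of G^k of size M − 2k − 1.

Choose a neighbour y_i ∉ X of each x_i. We have y_{1−k}, y₂ ∈ K. Since k ≥ 3, we also have y₂, y₄, y₅, y₆ ∈ K′. These four vertices are distinct, because |B(x_h)| = M means that distinct walks from x_h have distinct ends.

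For i ≥ 4, the distance from y_{1−k} to y_i is at least (i+k−1) − 2 > k. Hence y₄, y₅, y₆ ∉ K. So B(y₂) contains three disjoint sets: K, {y₄,y₅,y₆}, and the 2k − 1 vertices x_i with |i−2| ≤ k−1. Their total size is M + 1, a contradiction.

*Step 2: planting.*

Choose p_j ∈ {s_j, s_j+h} with x_{p_j} good. If |B(x_{p_j})| = M, plant a pair for x_{p_j} in B(x_{p_j}) ∖ X. Let Z be the set of planted vertices. The indices p_j differ by more than 4h from one another and from 0 and ℓ. Therefore the vertices of Z are pairwise far, and none is adjacent to an end of X.

*Step 3: colouring towards X.*

Colour the vertices outside X ∪ Z in order of non-increasing distance from X. Let v have distance r ≥ 1 from X. Follow a shortest path from v to X, and continue along X towards a farthest end. Let v,v₁,…,v_k be the beginning of this walk. Each v_i is closer to X than v is, so it is uncoloured unless it lies in Z.

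If r = 1, or if r = 2 and v₂ is an end of X, then no v_i lies in Z. Lemma 4 applies to the k walks v v₁…v_i.

Otherwise v₂ has a neighbour v′ ∉ {v₁,v₃} that is closer to X than v is. For r = 2 take its other neighbour on X, and for r ≥ 3 take any third neighbour. Adding the walk v v₁ v₂ v′ gives k + 1 walks from v. No two of their ends are far, so the ends include at most one vertex of Z and carry at most one colour. Lemma 4 applies again.

*Step 4: colouring X.*

Since X is a shortest path, G^k induces on X the graph H of Lemma 6. The vertex x_i has at least

$$(M-k)-(M-1-\deg_H(i))=\deg_H(i)+1-k$$

available colours, and each x_{p_j} has at least one more. Lemma 6 completes the colouring. ∎

## 4. Eigenvalues

Put q = d − 1. Define

$$P_{-1}=0,\qquad P_0=1,\qquad P_{j+1}=xP_j-qP_{j-1},$$

and put F₀ = 1 and F_j = P_j − P_{j−2} for j ≥ 1. If A is the adjacency matrix of a d-regular graph, then F_j(A) counts non-backtracking walks of length j. Thus the polynomial

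$$\Phi=F_0+\dots+F_k=P_k+P_{k-1}$$

counts those of length at most k.

In this section k is fixed and asymptotic notation refers to d → ∞. Eigenvalues are counted with multiplicity.

**Proposition 8.** Let Ψ = P_k + σP_{k−1}, where either σ = 1 and k ≥ 3, or σ = 0 and k ≥ 6. There is no sequence of d-regular graphs with d → ∞, of orders n and adjacency matrices A, such that for some 1 ≤ δ = d^{o(1)}:

(a) all but O(n d^{−k/2}) eigenvalues θ of A satisfy |Ψ(θ)| ≤ δ;

(b) tr F_j(A) = o(n d^{j/2}) for 1 ≤ j ≤ k−1.

The eigenvalues of such graphs would lie in k tiny clusters of unequal sizes. We show that the conjugates of an eigenvalue of high algebraic degree are spread almost evenly over the clusters. Eigenvalues of bounded degree must then explain the imbalance, and their traces rule this out.

The use of discriminants goes back to Schur [21]. Integrality of sums of eigenvalues is a classical tool for Moore graphs [3, 7]. The distribution of conjugates is also central to the proof of the Bannai–Ito conjecture [2].

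*Proof.* Suppose that such a sequence exists. We pass to subsequences freely.

**Step 1: clusters.** Put ε = q^{−1/2} and φ_i = iπ/h. Define polynomials U_j by U_j(2cos φ) = sin((j+1)φ)/sin φ. Then P_j(x) = q^{j/2}U_j(εx).

For small real ε, the polynomial U_k + σεU_{k−1} has simple real roots λ₁(ε),…,λ_k(ε). They are analytic in ε, with λ_i(0) = 2cos φ_i. The roots of Ψ are ρ_i = λ_i(ε)/ε, and their mutual distances are Θ(√q).

Suppose that |Ψ(θ)| ≤ δ, and let ρ_i be a root nearest to θ. Every other root is at distance Ω(√q) from θ. Since Ψ is monic,

$$|\theta-\rho_i|\le\eta,\qquad\text{where }\eta=O(\delta q^{-(k-1)/2})=q^{-(k-1)/2+o(1)}. \tag{5}$$

We put such an eigenvalue in *cluster i*. The other eigenvalues are *outliers*. They have absolute value at most d.

**Step 2: the proportion of eigenvalues in cluster i tends to**

$$w_i=\frac{2\sin^2\varphi_i}{h}=\frac{1-\cos2\varphi_i}{h}.$$

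Since P_j = F_j + F_{j−2} + ⋯, hypothesis (b) gives n^{−1}∑_θ U_j(εθ) → 0 for 1 ≤ j ≤ k−1. By (a), the outliers contribute O(d^{(j−k)/2}) = o(1) to this average. So every limit point y of the vector of proportions satisfies

$$\sum_i y_i=1,\qquad \sum_i y_i\,U_j(2\cos\varphi_i)=0\quad(1\le j\le k-1).$$

This system has a unique solution, since deg U_j = j and the numbers cos φ_i are distinct. By orthogonality of sines, the solution is w = (w₁,…,w_k).

**Step 3: conjugates.** Let f be a monic irreducible factor, over ℚ, of the characteristic polynomial of A. It has integer coefficients and distinct real roots. Suppose that it has degree m, with m_i roots in cluster i and m₀ outliers. If m₀ = 0, call (m₁,…,m_k) the *type* of f.

By a diagonal argument, we may assume that each vector in ℤ^k occurs as a type either in all but finitely many graphs of the sequence, or in only finitely many. Call vectors of the first kind *persistent*. Let Λ ⊆ ℝ^k be the span of **1** = (1,…,1) and the persistent vectors. We claim that

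$$w\in\Lambda. \tag{6}$$

For distinct roots θ,θ′ of f, the quantity log_q|θ−θ′| is at most

- 1/2 − k/2 + o(1) if they lie in the same cluster;
- 1/2 + o(1) if they lie in different clusters;
- 1 + o(1) if at least one is an outlier.

The error terms are uniform in f. The discriminant of f is a nonzero integer. Summing over ordered pairs of roots therefore gives

$$0\le\Big(\frac12+o(1)\Big)m^2-\frac k2\sum_{i=1}^k m_i(m_i-1)+m_0m .$$

Put p_i = m_i/m and p = (p₁,…,p_k). Then ‖p‖² ≤ 1/k + 1/m + 2p₀/k + o(1). Since p₁ + ⋯ + p_k = 1 − p₀, it follows that

$$\|p-\mathbf 1/k\|^2\le \frac1m+2p_0+o(1). \tag{7}$$

Fix a positive integer D. Far enough along the sequence, every factor with m₀ = 0 and m ≤ D has persistent type, so p ∈ Λ. For every other factor, 1/m ≤ 1/D or 1/m ≤ p₀. By (7), all factors satisfy

$$\operatorname{dist}(p,\Lambda)^2\le \frac1D+3p_0+o(1).$$

Average over the irreducible factors, with multiplicity, giving each the weight m/n. The average of p tends to w, and the average of p₀ tends to 0. By convexity, dist(w,Λ)² ≤ 1/D. Since D is arbitrary, (6) follows.

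**Step 4: the case σ = 1, k ≥ 4.** We first compute the coefficient γ_i of ε³ in λ_i(ε).

Write λ_i(ε) = 2cos φ. The equation sin hφ + ε sin kφ = 0 is equivalent, near φ_i, to φ = φ_i + ψ(φ)/h, where

$$\psi(\varphi)=\arg\big(1+\varepsilon e^{\sqrt{-1}\,\varphi}\big)=\varepsilon\sin\varphi-\frac{\varepsilon^2}{2}\sin2\varphi+\frac{\varepsilon^3}{3}\sin3\varphi-\cdots.$$

Lagrange inversion gives

$$\lambda_i(\varepsilon)=2\cos\varphi_i+\sum_{r\ge1}\frac1{r!\,h^r}\,\frac{\partial^{r-1}}{\partial\varphi^{r-1}}\big(-2\psi^r\sin\varphi\big)\Big|_{\varphi=\varphi_i}.$$

Evaluating at φ = φ_i, we obtain

$$\gamma_i=-\frac{2\sin\varphi\sin3\varphi}{3h}+\frac{(\sin^2\varphi\,\sin2\varphi)'}{h^2}-\frac{(\sin^4\varphi)''}{3h^3}.$$

The three numerators are 1, 1 and 2 times cos 2φ − cos 4φ. Hence

$$\gamma_i=-\frac{k(k-1)}{3h^3}\,(\cos2\varphi_i-\cos4\varphi_i).$$

Since ∑_{i=0}^k cos 2jφ_i = 0 for j = 1,2,3, we have ∑_i (1 − cos 2φ_i)(cos 2φ_i − cos 4φ_i) = −h/2. Therefore

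$$\langle w,\gamma\rangle=\frac{k(k-1)}{6h^3}\ne0. \tag{8}$$

Call a vector v *symmetric* if v_i = v_{h−i} for all i. The symmetric vectors of Λ form a subspace defined over ℚ, and by (6) it contains w. By (8), there is thus a symmetric vector v with ⟨v,γ⟩ ≠ 0 that is an integer combination of **1** and finitely many persistent vectors. Fix such a v.

The sum of the roots of a monic integer polynomial is an integer. Apply this to Ψ and to factors of the persistent types used in v. By (5) and k ≥ 4,

$$\operatorname{dist}\Big(\sum_i v_i\rho_i,\ \mathbb Z\Big)=O(\eta)=o(1/q). \tag{9}$$

On the other hand, U_j(−x) = (−1)^jU_j(x) gives λ_{h−i}(ε) = −λ_i(−ε). So ∑v_iλ_i(ε) is an odd function of ε, and

$$\sum_i v_i\rho_i=a+\frac{\langle v,\gamma\rangle}{q}+O(q^{-2})$$

for a constant a. Now (9) forces first a ∈ ℤ and then ⟨v,γ⟩ = 0, a contradiction.

**Step 5: the case σ = 1, k = 3.** Here Ψ = x³ + x² − 2qx − q and w = (1/4, 1/2, 1/4). Since Ψ(−1/2) = 1/8, estimate (5) shows that −1/2 is within η of ρ₂. Thus |2θ+1| is at most q^{−1+o(1)} in cluster 2, at most q^{1/2+o(1)} in the other clusters, and at most q^{1+o(1)} for outliers. Hence

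$$|\det(2A+I)|\le q^{(-1/4+o(1))n}<1.$$

But this determinant is an odd integer, a contradiction.

**Step 6: the case σ = 0, k ≥ 6.** Here ρ_i = 2√q cos φ_i. Let v be persistent, and put α = ∑4v_i cos²φ_i. The sum of the squares of the roots of a factor of type v is an integer. So

$$\operatorname{dist}(q\alpha,\mathbb Z)=O(\sqrt q\,\eta)\le q^{-2+o(1)}.$$

By Roth's theorem [19], an irrational algebraic number α satisfies dist(qα,ℤ) > q^{−3/2} for all large integers q. Thus α is rational, and so is ⟨v,w⟩. Also ⟨**1**,w⟩ = 1.

Let τ be an automorphism of the hth cyclotomic field, applied to w coordinatewise. By the preceding paragraph, τw − w is orthogonal to Λ. By (6), ⟨w, τw − w⟩ = 0. But τ permutes the coordinates of w, so ‖τw‖ = ‖w‖, and therefore τw = w. This holds for every τ, so cos(2π/h) is rational. That is false for h ≥ 7. ∎

## 5. Proofs of the theorems

Every connected graph of maximum degree at most d is a subgraph of a connected d-regular graph. To see this, repeatedly take two copies and join corresponding vertices of degree less than d. This cannot decrease ch(G^k).

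**Proposition 9.** For each k ≥ 3 there is b ∈ (0,1) such that, for all large d, every connected d-regular graph G satisfies ω(G^k) ≤ M − d^b.

*Proof.* Otherwise there is a sequence of such graphs with d → ∞, each with a clique K of G^k such that |K| ≥ M − δ, where 1 ≤ δ = d^{o(1)}. We may assume δ ≤ √d. Put Y = V(G) ∖ K.

Every row of Φ(A) sums to M, and its entries on K × K are at least 1. So for x ∈ K,

$$\sum_{y\in K}\big(\Phi(A)_{xy}-1\big)+\sum_{y\in Y}\Phi(A)_{xy}\le\delta, \tag{10}$$

and all terms are nonnegative. In particular |B(x) ∩ Y| ≤ δ.

We first show that Y is small. If v is within distance 2 of some x ∈ K, then all d > δ neighbours of v lie in B(x), so one of them is in K. Thus no vertex has distance exactly 2 from K. Since G is connected, every y ∈ Y has a neighbour x ∈ K.

The M(d,k−1) non-backtracking walks of length at most k−1 starting at this x all end in B(y). By (10), they reach at least M(d,k−1) − δ distinct vertices of K. Double counting gives

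$$|Y|\,\big(M(d,k-1)-\delta\big)\le\delta|K|.$$

Hence |Y| = O(δd) = O(d^{3/2}), and n = (1+o(1))d^k.

Let E have entries Φ(A)_{xy} − 1 on K × K and zero elsewhere. It is symmetric and nonnegative, so its operator norm is at most δ by (10). The matrix Φ(A) − E has rank at most 1 + 2|Y|, and on its kernel ‖Φ(A)z‖ ≤ δ‖z‖. Therefore at most 1 + 2|Y| = O(n d^{−k/2}) eigenvalues θ of A have |Φ(θ)| > δ. This is hypothesis (a) of Proposition 8, with σ = 1.

For (b), we have tr F₁(A) = 0. Let 2 ≤ j ≤ k−1. The diagonal entries of F_j(A) are at most δ on K, by (10), and at most d^j on Y. Hence

$$0\le\operatorname{tr}F_j(A)\le\delta n+O(d^{\,j+3/2})=o(nd^{\,j/2}).$$

This contradicts Proposition 8. ∎

**Proof of Theorem 2.** We may assume that G is connected and d-regular. Take b from Proposition 9 and put t = ⌊d^{b/2}/2⌋. Then 4t² ≤ d^b ≤ d, so for large d Proposition 5 gives ch(G^k) ≤ M − t. Thus c = b/3 works for large d. If G has diameter at most k, then G^k is complete, which gives the last assertion. ∎

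**Proof of Theorem 1.** For k = 2, Cranston and Rabern [6] proved ch(G²) ≤ d² − 1 = M(d,2) − 2 for every connected graph of maximum degree d ≥ 3, except the Moore graphs of diameter two. These have d ∈ {3,7,57}, so there are finitely many.

Let k ≥ 3. By Theorem 2 there is d₁ such that every exception has maximum degree d < d₁. Embed an exception in a connected d-regular graph. By Proposition 7 this graph has diameter less than ℓ, and ℓ depends only on k. So every exception has at most M(d₁,ℓ) vertices. ∎

**Proof of Theorem 3.** Otherwise there is a sequence of d-regular graphs of girth at least g with d → ∞ and n = n₀(d,g) + e, where 0 ≤ e ≤ d^{o(1)}. Write g = 2k+1 or g = 2k+2. Then tr F_j(A) = 0 for 1 ≤ j ≤ k−1, so (b) holds. Let J be the all-ones matrix.

If g = 2k+1, then J − Φ(A) is a symmetric 0–1 matrix with row sums e. So all eigenvalues but one satisfy |Φ(θ)| ≤ e. This contradicts Proposition 8 with σ = 1.

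If g = 2k+2, then k ≥ 6. For an edge uv, consider the non-backtracking walks starting at u that have length at most k, or have length k+1 and begin with uv. They have n₀(d,g) distinct ends. Summing over the neighbours v of u shows that

$$d\,\Phi(A)+F_{k+1}(A)=(A+dI)P_k(A)$$

has entries at most d and row sums d·n₀(d,g). So dJ − (A+dI)P_k(A) is symmetric and nonnegative, with row sums de. Hence all eigenvalues but one satisfy |(θ+d)P_k(θ)| ≤ de. Among them, those with θ ≥ −d/2 satisfy |P_k(θ)| ≤ 2e.

An eigenvalue θ < −d/2 has |F_k(θ)| = Ω(d^k). Since F_k(A) is a 0–1 matrix, tr F_k(A)² = n d q^{k−1} = O(d^{2k}). So there are only O(1) such eigenvalues. Thus (a) holds with σ = 0 and δ = 2e+1, contradicting Proposition 8. ∎

For background on Brooks-type orderings and on choosability, see [14] and [15].
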